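\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddb}{i\partial\bar\partial}
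\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}
\setlist{itemsep=3pt,topsep=5pt}
\title{Canonical Neighbourhoods and Ancient Solutions\\
of the K\"ahler--Ricci Flow on K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
We prove a canonical neighbourhood theorem for the K\"ahler--Ricci flow
in complex dimension two and classify its models, the noncollapsed
ancient solutions of Type~I. Each model lives on a del Pezzo surface or
on one of four noncompact surfaces. It is determined by its ray of
K\"ahler classes, and every ray occurs. Exactly five models are
noncompact: four are shrinking solitons, and the fifth flows from the
BCCD soliton to the FIK soliton. The canonical neighbourhood theorem
holds on all complete surfaces of bounded geometry. It includes a
Type~I bound that is uniform over all normalized initial data.
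\end{abstract}

\section{Introduction}

For the Ricci flow in dimension three, Perelman \cite{Per} showed that
regions of large curvature are modelled on ancient solutions, uniformly
over all normalized initial metrics. Brendle \cite{Bre} and
Brendle--Daskalopoulos--Sesum \cite{BDS} determined these ancient
solutions. For the K\"ahler--Ricci flow on a compact surface, every
finite-time singularity is now known to be of Type~I. This is due to
Conlon--Hallgren--Ma \cite{CHM} when the volume does not collapse, and to
Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ}, Xu--Zhang \cite{XZ} and
Xu--Zhou \cite{XZh} when it does. The tangent flows are then among the
shrinking solitons classified in \cite{CCD,BCCD,LW}. These results
concern one flow on one compact surface. Their constants depend on the
flow, and they do not describe the limits of sequences of flows, which
need not be solitons.

We prove analogues of both three-dimensional theorems. A \emph{flow} is
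a solution of
\begin{equation}\label{eq:krf}
 \partial_t\omega(t)=-\Ric(\omega(t))
\end{equation}
on a connected complex surface, with complete time slices and bounded
curvature on compact time intervals. An ancient flow is
\emph{noncollapsed} if its Nash entropy is bounded below. It is of
\emph{Type~I} if $\limsup_{t\to-\infty}|t|\sup|\Rm|<\infty$. An ancient
flow with both properties is a \emph{model flow}. A \emph{model surface}
is a del Pezzo surface or one of
\begin{equation}\label{eq:four}
 \C^2,\qquad \PP^1\times\C,\qquad \Bl_0\C^2,\qquad
 B=\Bl_p(\PP^1\times\C).
\end{equation}
The surfaces \eqref{eq:four} carry the Gaussian soliton, the cylinder,
the FIK soliton \cite{FIK} and the BCCD soliton \cite{BCCD}, respectively.

\begin{theorem}[Classification]\label{thm:ancient}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The underlying surface of every model flow is a model surface.
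\item For every model surface $M$ and every $\alpha\in H^2(M;\R)$ there
is a model flow on $M$ with
\begin{equation}\label{eq:class}
 [\omega(t)]=\alpha-2\pi t\,c_1(M).
\end{equation}
It is unique up to an automorphism acting trivially on $H^2(M;\R)$.
\item Up to biholomorphism, parabolic rescaling and time translation,
there are exactly five noncompact model flows. Four are the solitons
above. The fifth lives on $B$ and is asymptotic to the BCCD soliton as
$t\to-\infty$. It contracts one $(-1)$-curve in finite time, with the FIK
soliton as tangent flow.
\end{enumerate}
\end{theorem}

Call a flow \emph{normalized} if it starts at $t=0$ with $|\Rm|\le1$ and
injectivity radius at least one. The surface may be noncompact.

\begin{theorem}[Canonical neighbourhoods]\label{thm:canonical}
Let $T_0<\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a constant $C$, depending only on $T_0$, such that every
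normalized flow on $[0,T)$ with $T\le T_0$ satisfies
\begin{equation}\label{eq:typeI}
 \sup_M|\Rm(g(t))|\le\frac{C}{T-t}.
\end{equation}
\item Let $(M_i,J_i,g_i(t))$ be normalized flows, and suppose that
$t_i\le T_0$ and $|\Rm|(x_i,t_i)\to\infty$. Then the scalar curvatures
$Q_i=R(x_i,t_i)$ tend to $+\infty$, and a subsequence of
\[
 \bigl(M_i,\,J_i,\,Q_ig_i(t_i+t/Q_i),\,x_i\bigr),\qquad t<0,
\]
converges smoothly to a nonflat model flow. The convergence extends to
$t=0$ on the open set where the curvature of the limit stays locally
bounded, and this set contains the base point.
\item There is an absolute constant $C_0$ such that
$\limsup_{t\nearrow T}(T-t)\sup_M|\Rm|\le C_0$ for every normalized flow
on $[0,T)$, $T<\infty$, unless $M$ is a del Pezzo surface.
\end{enumerate}
\end{theorem}

In particular, finite-time singularities on complete noncompact surfaces
of bounded geometry are of Type~I. Part~(b) also gives the pinching
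estimate $|\Rm|\le C(T_0)(1+|R|)$. The Type~I hypothesis of
Theorem~\ref{thm:ancient} can often be dropped. Write $\Theta_\infty$ for
the exponential of the infimum of the Nash entropy of an ancient flow.

\begin{corollary}\label{cor:automatic}
A noncollapsed ancient flow is a model flow if $\Theta_\infty>1/2$, or if
its underlying surface is one of \eqref{eq:four}.
\end{corollary}

\begin{remark}
The threshold $1/2$ is attained by the static Eguchi--Hanson metric. We
do not classify the ancient flows that are not of Type~I.
Theorem~\ref{thm:canonical} shows that they do not arise as blow-up
limits of normalized flows in bounded time. The estimate
\eqref{eq:typeI} fails in complex dimension three \cite{MT}.
\end{remark}

Ancient K\"ahler--Ricci flows with nonnegative bisectional curvature were
studied by Li \cite{LiAncient}; we assume no sign condition. Ancient Ricci
flows that come out of a \emph{compact} soliton were constructed by
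Kr\"oncke \cite{Kroencke} and parametrized by Li \cite{LiParam}. The
compact case of Theorem~\ref{thm:ancient} is a cohomological counterpart
of those results, in the form of Kronheimer's Torelli theorem \cite{Kro}.
Their setting does not include the BCCD soliton, which has a cylindrical
end. For a finiteness theorem about noncollapsed flows on K\"ahler
surfaces, see Fluck \cite{Fluck}.

The proof has two main parts. The first is uniqueness. The difference of
the potentials of two flows is a subsolution of one heat equation and a
supersolution of the other. This controls it on the whole end, in a norm
with polynomial weight. On the soliton, the modes that do not decay are
pluriharmonic or come from automorphisms. The distance between the flows
therefore contracts from one scale to the next, and must vanish. The
iteration is similar to that of Sz\'ekelyhidi \cite{Sze} for Calabi--Yau
metrics.

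The second part excludes orbifold points. A sequence of flows violating
\eqref{eq:typeI} has a limit with a singular point of density at most
$1/2$. If the limit is noncompact, no global contraction is available.
We recover a local one from the end of the tangent flow, and then apply
the symplectic obstruction of \cite{XZh}. If the limit is compact, the
uniqueness theorem gives the contradiction. The use of the threshold
$1/2$ comes from \cite{CCHZ}, and the exactness of small-scale limits
comes from \cite{XZh}. We use Bamler's theory
\cite{Bam1,Bam2,Bam3,Bam4}, the classification of smooth solitons
\cite{LW}, and the Type~I theorem for a single compact flow.

Section~\ref{sec:limits} collects the facts on shrinking limits.
Section~\ref{sec:unique} proves uniqueness. Section~\ref{sec:tangent}
shows that tangent flows on noncompact surfaces are smooth, and
Section~\ref{sec:proofs} proves the main results.

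\section{Shrinking limits}\label{sec:limits}

\subsection{Conventions and compactness}

Put $\Delta=\tr_\omega\ddb$ and $\Box=\partial_t-\Delta$. We write
$\nu_{x,t;s}$ for the conjugate heat kernel measures and
$\NN_{x,t}(\tau)$ for the pointed Nash entropy. A \emph{point at time
$T$} of a flow on $[0,T)$ is a conjugate heat flow $(\nu_t)$ of
probability measures with variance $O(T-t)$. It is a limit of conjugate
heat kernels and is allowed as a base point.

A \emph{shrinker} is a complete K\"ahler orbifold surface $(Z,\omega_Z)$
with isolated singularities, such that $\Ric(\omega_Z)+\ddb f=\omega_Z$
and $\nabla f$ is real holomorphic. Then $R\ge0$, the function $f$ grows
quadratically, and the volume grows polynomially \cite{CZ}. Put
$\Delta_f=\Delta-\frac12\nabla f$ and normalize $f$ by $\Delta_ff=-f$.
Then
\begin{equation}\label{eq:soliton}
 \int_Zfe^{-f}\,dV=0,\qquad R+|\nabla f|^2=2(f+2).
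\end{equation}
The associated flow is $\omega_Z(t)=|t|\varphi_t^*\omega_Z$, where
$\varphi_t$ is generated by $\nabla f/(2|t|)$ and
$\varphi_{-1}=\mathrm{id}$. The \emph{density} of $Z$ is the exponential
of the constant Nash entropy at $t=0$.

We use the following results of \cite{Bam1,Bam2,Bam3,HN}. They hold for
complete flows by \cite[Appendix~A]{Bam4}.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} The entropy is nonpositive and nonincreasing in $\tau$.
For normalized flows on $[0,T_0]$ it is at least $-Y(T_0)$. Such a bound
gives $\kappa$-noncollapsing and the bound $C(t-s)^{-2}$ on the heat
kernel. There is $\varepsilon_0>0$ such that
$\NN_{x,t}(r^2)\ge-\varepsilon_0$ implies
$|\Rm|(x,t)\le(\varepsilon_0r)^{-2}$. On an ancient flow,
$\NN_{x,t}(\tau)\to\log\Theta_\infty$ as $\tau\to\infty$ for every base
point.
\item\label{B2} The measures $\nu_{x,t;s}$ satisfy the Poincar\'e
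inequality and Gaussian concentration at the scale $\sqrt{t-s}$. The
$W_1$-distance between two conjugate heat flows is nondecreasing in time.
\item\label{B3} Under a lower entropy bound, the entropy passes to limits
of pointed flows. Suppose that the flows are defined on intervals
exhausting $(-\infty,0)$ and that $\NN_{x_i,0}(\tau)\to\log\Theta$ for
every $\tau>0$. Then a subsequence converges to a shrinker $Z$ of density
$\Theta$. There are embeddings $\psi_i$ of an exhaustion of $Z_\reg$
along which the metrics, complex structures and heat kernel measures at
time $-1$ converge smoothly. See \cite[Theorems~2.10, 2.18, 2.46]{Bam3}
and \cite[Theorem~2.8]{CHM}.
\item\label{B4} If this limit has an orbifold point, there are points
$y_i$ with $\limsup\NN_{y_i,-1}(1)\le-\log2$. Indeed, the tangent flow at
that point is $\C^2/\Gamma$, of density $1/|\Gamma|$; see also
\cite[Section~5]{CCHZ}.
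\end{enumerate}
The entropy statements and \ref{B3} remain true when the flows are
themselves orbifold limits. One approximates them by smooth flows and
takes a diagonal sequence. The embeddings factor through the regular
parts of the orbifolds, because a ball of controlled geometry and
definite heat kernel measure lies in the image of $\psi_i$
\cite[proof of Theorem~1.2]{Bam4}.

We also use pseudolocality in the form of \cite[Theorem~1.2]{Lu}. If a
ball of radius $r$ has $|\Rm|\le r^{-2}$ and volume at least $\kappa r^4$,
then $|\Rm|\le(\varepsilon r)^{-2}$ on the concentric ball of radius
$\varepsilon r$ for a time $(\varepsilon r)^2$, where
$\varepsilon=\varepsilon(\kappa)$.

\subsection{Smooth shrinkers and rational curves}

By \cite[Theorem~1.1]{LW}, the smooth shrinkers are the four solitons on
\eqref{eq:four} and the solitons on del Pezzo surfaces. Each del Pezzo
surface has one \cite{Tian,WZ}, unique up to $\Aut^0$ \cite{TZhu}. The
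densities of the noncompact ones, in the order of \eqref{eq:four}, are
\begin{equation}\label{eq:densities}
 1,\qquad \frac2e,\qquad
 \frac{1+\sqrt2}{2}e^{\sqrt2-2}\approx0.672,\qquad
 \min_{\gamma>0}\frac{e^{2\gamma-2}(1-e^{-\gamma})}{\gamma^2}\approx0.562.
\end{equation}
They are distinct and larger than $1/2$.

Call a smooth rational curve $F$ \emph{persistent} if $F^2\ge-1$. Its
normal bundle has no $H^1$, so it survives small deformations of the
complex structure. Its area decreases under \eqref{eq:krf} at the rate
$2\pi(F^2+2)\ge2\pi$. Every nonflat smooth shrinker contains a persistent
curve.

\begin{lemma}\label{lem:fibration}
Let $M$ be a complete K\"ahler surface of bounded geometry that contains
a smooth rational curve $F$ with $F^2=0$. Then $F$ is a fibre of a proper
holomorphic map $\pi:M\to\Sigma$, with connected fibres, onto a Riemann
surface.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the normalization of the component of the cycle space
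through $F$. It has dimension one. Its members are connected and have the
same area, so the monotonicity formula bounds their diameters. By
Bishop's theorem, the evaluation map from the universal cycle to $M$ is
proper. By Remmert's theorem it is surjective. A general member is
irreducible with square zero, so it is disjoint from all other members.
The evaluation map is therefore finite and bimeromorphic, hence an
isomorphism.
\end{proof}

\begin{lemma}\label{lem:delpezzo}
Let $J_i\to J$ smoothly on a closed manifold $S$, where $(S,J)$ is del
Pezzo with soliton $\omega_S$. For large $i$, the surfaces $(S,J_i)$ are
del Pezzo and carry solitons converging to $\omega_S$. If they are all
biholomorphic to one surface $M$, there are biholomorphisms
$M\to(S,J_i)$ that subconverge to a biholomorphism $M\to(S,J)$.
\end{lemma}

\begin{proof}
In degree at least five, $(S,J)$ is rigid. In degree at most four it is
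K\"ahler--Einstein without holomorphic vector fields, and the implicit
function theorem applies. For the last assertion, choose the
biholomorphisms to be isometries of the solitons and use the
Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}\label{lem:small}
Consider flows on $[-1,0]$ with $\NN_{x_i,0}(1)\ge-Y$ and
$|\Rm|(x_i,0)\to\infty$. After passing to a subsequence, the following
holds whenever $\rho_i\to0$ sufficiently slowly. The rescalings by
$\rho_i^{-2}$ at $(x_i,0)$ subconverge to a shrinker of density less than
one. If the flows are smooth and exist on $[-1,1]$, this shrinker has an
orbifold point.
\end{lemma}

\begin{proof}
Along a subsequence, $\NN_{x_i,0}(\tau)$ converges pointwise to a monotone
function. By \ref{B1}, its values lie in $[-Y,-\varepsilon_0]$. Let
$\log\Theta$ be its limit at $\tau=0$. If $\rho_i\to0$ slowly, then
$\NN_{x_i,0}(\rho_i^2\tau)\to\log\Theta$ for all $\tau$, and \ref{B3}
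applies. A smooth limit would contain a persistent curve. The $i$-th flow
would then contain one of area $O(\rho_i^2)$ at time $-\rho_i^2$, whose
area at time $1$ would be negative.
\end{proof}

\subsection{The end of an orbifold shrinker}

\begin{lemma}\label{lem:exact}
A shrinker whose K\"ahler form is exact on $Z_\reg$ is a flat cone
$\C^2/\Gamma$.
\end{lemma}

\begin{proof}
The links of the orbifold points have no real $H^1$, so there is a
primitive $\lambda$ that is smooth on the whole orbifold. The Killing
field $\xi=J\nabla f$ preserves the proper function $f$ and hence
generates a compact torus. Average $\lambda$ over it. Since
$\iota_\xi\omega_Z=-df$, we get $\lambda(\xi)=f-c$ with $c=\min f$. The
field $Y$ defined by $\iota_Y\omega_Z=\lambda$ has divergence $2$ and
satisfies $Yf=f-c$. Thus
\[
 \int_Z\bigl(2\chi(f)+(f-c)\chi'(f)\bigr)\,dV=0,
 \qquad \chi\in C_c^\infty(\R).
\]
Let $\chi(s)$ tend to $e^{-s}$. By \eqref{eq:soliton} we obtain $c=-2$,
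and then $R=0$ at a minimum of $f$. The strong maximum principle gives
$\Ric=0$. So $\nabla^2f=g$, and $Z$ is isometric to its tangent cone at
that point.
\end{proof}

The next statement is proved for smooth shrinkers in \cite{LW} and for
tangent flows of compact flows in \cite{CHM,CCHZ}. We give a short proof
that covers our setting.

\begin{proposition}\label{prop:ends}
Let $Z$ be a tangent flow of a normalized flow at a point at time $T$.
Then $Z$ has finitely many orbifold points. Either $|\Rm|\to0$ at
infinity, or $Z_\reg$ contains a smooth rational curve of square zero.
\end{proposition}

\begin{proof}
\emph{Bounded curvature.}
Suppose that $z_k\in Z_\reg$ and $|\Rm|(z_k)\to\infty$. Then
$z_k\to\infty$. The function $h=|t|(f\circ\varphi_t+2)$ satisfies
\[
 \Box h=-2,\qquad |\nabla h|^2=2h-t^2R,\qquad \nabla^2h=g-|t|\Ric
\]
along the soliton flow. Put $r_k=h(z_k,-1)\to\infty$. Apply
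Lemma~\ref{lem:small} to this flow at $(z_k,-1)$, with
$\rho_k^2r_k\to\infty$. Call the limit $Z'$, and put $t_k=-1-\rho_k^2$.

The periods of $\rho_k^{-2}\omega_Z(t_k)$ on $Z_\reg$ lie in
$2\pi|t_k|\rho_k^{-2}\Z$. On any fixed integral cycle in $Z'_\reg$ they
converge, so they vanish for large $k$. By Lemma~\ref{lem:exact},
$Z'=\C^2/\Gamma$. Here $\Gamma\ne1$, since the density is less than one.

Let $A_k\subset Z$ be the image of a fixed annulus in $Z'$. Its measure
under $\nu_{z_k,-1;t_k}$ is bounded below. Take a cutoff $\eta$ supported
in $[1/2,2]$ with $\eta(1)=1$. Then $|\Box\eta(h/r_k)|\le C/r_k$. The heat
kernels of $Z$ are locally bounded, hence smooth across the orbifold
points, and so
\[
 \int_Z\eta(h/r_k)\,d\nu_{z_k,-1;t_k}\ge1-C/r_k.
\]
It follows that $h\ge r_k/2$ somewhere on $A_k$. In the metric
$\rho_k^{-2}g_Z(t_k)$ we have $|\nabla^2h|\to0$ on $A_k$, while
$|\nabla h|^2=2\rho_k^2h+o(1)\to\infty$ at that point. The normalized
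gradients converge to a nonzero parallel field on an annulus in
$\C^2/\Gamma$. This is impossible, so $Z$ has bounded curvature.

\step{The dichotomy}
At an orbifold point $\nabla f=0$, so $2(f+2)=R$ is bounded there. Hence
there are finitely many such points. Suppose that $|\Rm|(z_k)\ge c>0$ and
$z_k\to\infty$. The soliton flows based at $z_k$ subconverge to a smooth,
nonflat, noncollapsed ancient flow. Since $\nabla^2f$ is bounded and
$|\nabla f|(z_k)\to\infty$, the limit has a parallel vector field. It is
therefore the cylinder; see \cite[proof of Proposition~3.1]{CCD}. Its
rational curves persist to $Z_\reg$.
\end{proof}

\section{Uniqueness of ancient solutions}\label{sec:unique}

Let $\omega(t)$ be a model flow, with $|\Rm|\le C/|t|$ for $t\le t_0<0$.
For $s<t\le t_0$ we have
\begin{equation}\label{eq:distortion}
 d_s\le d_t+C\sqrt{|s|},\qquad
 \int\exp\Bigl(\frac{d_s(x,\cdot)}{\sqrt{|s|}}\Bigr)\,d\nu_{x,t;s}\le C.
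\end{equation}
The first bound is \cite[Lemma~8.3]{Per}. The second follows by summing
\cite[Proposition~9.5]{Bam1} over dyadic time intervals and using
\ref{B2}. Thus the flows $2^{-k}\omega(2^kt)$, based at a fixed point,
subconverge smoothly to smooth shrinkers of density $\Theta_\infty$, which
we call \emph{blow-downs}. Every compact subset of the surface lies, for
large $k$, in the image of one fixed ball of the blow-down. If the surface
is noncompact, all blow-downs are isomorphic by \eqref{eq:densities}.

\begin{proposition}\label{prop:unique}
A compact model flow lives on a del Pezzo surface, and a model flow with
BCCD blow-down lives on $B$. Two such flows on the same surface with the
same K\"ahler classes differ by an automorphism acting trivially on $H^2$.
\end{proposition}

\subsection{The asymptotic gauge}

Realize $B$ as $\{(z,[a:b:c])\in\C\times\PP^2:ab=zc^2\}$, and put $u=a/c$,
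$v=b/c$ and $B_R=\{|z|<R\}$. The fibre over $z=0$ consists of two
$(-1)$-curves $E_1,E_2$, which meet at the \emph{node} $u=v=0$. The map
$(z,u):B\to\C\times\PP^1$ contracts $E_2$ to the origin. Let
$G=(\C^*)^2$ act diagonally on $(u,v)$.

By \cite[Theorem~A]{CCD} and \cite{BCCD}, the BCCD metric is toric and is
unique up to $G$ among toric solitons. In particular it has a holomorphic
isometry exchanging $E_1$ and $E_2$. The maps $\varphi_t$ lie in $G$, and
$\ell=\varphi_{-2}$ contracts both $u$ and $v$. Write $z\circ\ell=\mu z$
with $0<\mu<1$. Holomorphic isometries fix the node, so the identity
component of their group is the compact torus of $G$.

For a del Pezzo surface put $G=\Aut^0$, $\ell=\varphi_{-2}$, $z=0$ and
$\mu=1/2$. In both cases $Z$ denotes the surface with its soliton, and
$K\subset G$ is the compact subgroup of isometries. It commutes with
$\ell$.

\begin{lemma}\label{lem:gauge}
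Let $\omega(t)$ be a model flow on $M$ that is compact or has BCCD
blow-down. Then $M$ can be identified with one of these surfaces $Z$, and
there are $\sigma_k\in G$ such that, as $k\to\infty$,
\begin{equation}\label{eq:gauge}
 \omega_k(t):=2^{-k}\sigma_k^*\omega(2^kt)\longrightarrow\omega_Z(t)
 \ \text{ in }C^\infty_{\mathrm{loc}},\qquad
 \ell_k:=\sigma_{k+1}^{-1}\sigma_k\longrightarrow\ell.
\end{equation}
If $M=Z$ already, the identification can be chosen to act trivially on
$H^2$.
\end{lemma}

\begin{proof}
\emph{The compact case.}
Every blow-down is del Pezzo. By Lemma~\ref{lem:delpezzo} it is
biholomorphic to $M$, and the convergence is realized by automorphisms.
By uniqueness of the soliton, an automorphism is a product of an element
of $G$ and an isometry. So we may take $\sigma_k\in G$. Since
$\omega_k(t)=2\ell_k^*\omega_{k+1}(t/2)$, all limit points of $\ell_k$ lie
in $K\ell$. Composing the $\sigma_k$ successively with elements of $K$
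gives $\ell_k\to\ell$.

\step{Holomorphic charts in the BCCD case}
Let $\psi_k$ be the convergence embeddings, and let $\pi:M\to\Sigma$ be
the fibration of Lemma~\ref{lem:fibration}. Fix $R$. The curves $E_1,E_2$
deform to holomorphic curves $E_1^k,E_2^k$ in $M$. So do the three disjoint
discs $\{u=1\}$, $\{u=2\}$, $\{u=\infty\}$ in $B_{2R}$, whose linearized
Cauchy--Riemann operators are surjective. By Bishop's theorem, the fibres
of $\pi$ that meet $\psi_k(B_R)$ converge to fibres of $B$. Hence each of
them meets each deformed disc once, and only $E_1^k\cup E_2^k$ is
singular.

Contract $E_2^k$. Parametrize the base by the third disc, and the fibres
by the cross ratio with the three discs. This gives holomorphic
coordinates $(z_k,u_k)$. They converge to $(z,u)$ away from the singular
fibre, and across it by Cauchy's formula on transverse discs. Translate
them so that $E_2^k$ maps to the origin, and let $R\to\infty$ slowly. We
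obtain \emph{holomorphic} embeddings $\Psi_k:B_{R_k}\to M$, with
$R_k\to\infty$, that realize the convergence.

By \eqref{eq:distortion}, the maps $h_k=\Psi_{k+1}^{-1}\Psi_k$ are defined
on an exhaustion of $B$. They fix the node. As before, after composing the
$\Psi_k$ with isometries, we have $h_k\to\ell$.

\step{Linearizing the transition maps}
Let $\ell_k\in G$ be the differential of $h_k$ at the node, and put
$g_k=\ell_k^{-1}h_k$. Then $g_k$ preserves the fibration and has the form
\[
 g_k(z,u)=\Bigl(zp(z),\ \frac{q_1(z)u+zq_2(z)}{1+q_3(z)u}\Bigr),
 \qquad p(0)=q_1(0)=1,
\]
where $(p,q_1,q_2,q_3)\to(1,1,0,0)$ locally uniformly as $k\to\infty$. For
$L=(\lambda_1,\lambda_2)\in G$ and $\lambda=\lambda_1\lambda_2$, the
coefficients of $L^{-1}g_kL$ are
\[
 p(\lambda z),\qquad q_1(\lambda z),\qquad
 \lambda_2q_2(\lambda z),\qquad \lambda_1q_3(\lambda z).
\]
Take $L_{k,m}=\ell_{m-1}\cdots\ell_k$, whose entries decay geometrically
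in $m-k$. On each $B_R$, the map $L_{k,m}^{-1}g_mL_{k,m}$ then differs from
the identity by at most $\epsilon_kq^{m-k}$, where $q<1$ and
$\epsilon_k\to0$. Moreover,
\[
 \Psi_mL_{k,m}=(\Psi_{m+1}L_{k,m+1})\circ(L_{k,m}^{-1}g_mL_{k,m}).
\]
Hence $\Psi_mL_{k,m}$ converges, as $m\to\infty$, to a holomorphic
embedding $\Phi_k:B\to M$. It satisfies $\Phi_k=\Phi_{k+1}\ell_k$ and
$\Psi_k^{-1}\Phi_k\to\mathrm{id}$. The image of $\Phi_k$ is independent of
$k$ and contains every compact subset of $M$, so it equals $M$. Identify
$M$ with $B$ by one $\Phi_{k_0}$, and put $\sigma_k=\Phi_{k_0}^{-1}\Phi_k$.
For the last assertion, conjugate if necessary by the isometry exchanging
$E_1$ and $E_2$.
\end{proof}

\subsection{Weighted estimates}

Fix a K\"ahler metric $\omega_*$ on $Z$. If $Z=B$, let it be the standard
product metric of $\C\times\PP^1$ on $\{|z|\ge1/2\}$. Fix a compact
neighbourhood $\mathcal U$ of $K$ in $G$.

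\begin{lemma}\label{lem:growth}
There is an integer $a$ such that, uniformly for large $k$ and
$\sigma\in\mathcal U$, the flow $\omega'=\sigma^*\omega_k$ satisfies
\begin{gather}
 |\omega'(-1)|_*+|\omega'(-1)^{-1}|_*+|\nabla_*\omega'(-1)|_*
 \le C(1+|z|)^a,\label{eq:poly}\\
 \int(1+|z|^N)\,d\nu_{x,t;-1}\le C_N\bigl(1+|z(x)|^N\bigr)
 \qquad(-1<t\le2^{-k}t_0,\ N\ge1).\label{eq:weight}
\end{gather}
The same bounds hold for $\omega_Z(t)$.
\end{lemma}

\begin{proof}
We may assume that $Z=B$ and $\sigma=\mathrm{id}$. Put
$L_j=\ell_{k+j-1}\cdots\ell_k$ and $z\circ L_j=\mu_jz$. Then
$\omega_k(-2^j)=2^jL_j^*\omega_{k+j}(-1)$. Given $x$, let $j\ge0$ be least
with $|\mu_jz(x)|\le1$. Then
\[
 j\le C\log(2+|z(x)|),\qquad |\mu_j|^{-1}\le C(1+|z(x)|).
\]
By \eqref{eq:gauge}, the metric $\omega_k(-2^j)$, its inverse and its
derivative are bounded by $Ce^{Cj}$ at $x$. We now integrate the flow from
$-2^j$ to $-1$, using $|\Rm|\le C|t|^{-1}$ and
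$|\nabla\Rm|\le C|t|^{-3/2}$. This costs another factor $Ce^{Cj}$ and
proves \eqref{eq:poly}.

Suppose that $d_{-1}(x,y)\le2^{m/2}$ for an integer $m\ge0$. By
\eqref{eq:distortion}, the points $L_{j+m}x\in\overline{B_1}$ and
$L_{j+m}y$ are a bounded distance apart for $\omega_{k+j+m}(-1)$. Hence
$|\mu_{j+m}z(y)|\le C$. Therefore
\[
 1+|z(y)|\le C\,(1+|z(x)|)\,(1+d_{-1}(x,y))^C.
\]
Together with \eqref{eq:distortion}, this gives \eqref{eq:weight}.
\end{proof}

We will apply this lemma to two flows, with a common $a$. Fix an integer
$N\ge a+5$ with $2\mu^N<1$, and let $C_1$ be the constant in
\eqref{eq:weight}. For functions $\phi$ and exact real $(1,1)$-forms
$\eta$, put
\[
 W=1+|z|^N,\qquad \|\phi\|_W=\sup|\phi|/W,\qquad
 \|\eta\|=\inf\{\|\phi\|_W:\ddb\phi=\eta\}.
\]

\begin{lemma}\label{lem:ddbar}
If exact real $(1,1)$-forms satisfy $|\eta_k|_*\le C(1+|z|)^{a+1}$ and
$\eta_k\to0$ locally uniformly, then $\|\eta_k\|\to0$.
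\end{lemma}

\begin{proof}
It suffices to show that $|\eta|_*\le(1+|z|)^{a+2}$ implies
$\|\eta\|\le C$. On a compact surface this follows from Green's formula.
On $B$ a potential $\phi$ exists, because $H^1(B,\mathcal O)=0$. Poisson's
equation on the section $\{u=\infty\}\cong\C$ has a solution bounded by
$C(1+|z|)^{a+5}$. After subtracting a harmonic function of $z$, we may
assume that $\phi$ restricts to this solution. Green's formula on the
fibres then bounds $\phi$ on $\{|z|\ge1\}$. The maximum principle for the
Laplacian of $\omega_*$ bounds it on $B_1$.
\end{proof}

For $\|\zeta\|_W<\infty$, let $w$ solve the heat equation along
$\omega_Z(t)$ with $w(-1)=\zeta$, and put $P\zeta=2\ell^*w(-1/2)$. By
\eqref{eq:weight},
\begin{equation}\label{eq:Pbound}
 |P^l\zeta|\le C_12^l\bigl(1+\mu^{lN}|z|^N\bigr)\|\zeta\|_W.
\end{equation}
The operator $-\Delta_f$ has discrete spectrum in $L^2(e^{-f})$ \cite{HN},
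and $P$ acts by $2^{1-\lambda}$ on its $\lambda$-eigenspace. Let $\Pi$ be
the orthogonal projection onto the eigenvalues $\lambda>1$.

\begin{lemma}\label{lem:linear}
Every function in $\ker\Pi$ has the form $h+\theta$, where $h$ is
pluriharmonic and $V=\frac12\nabla\theta$ belongs to the Lie algebra of
$G$. Moreover, $P^l\Pi\to0$ as $l\to\infty$ in the operator norm of
$\|\cdot\|_W$.
\end{lemma}

\begin{proof}
The field $\xi=J\nabla f$ preserves the eigenspaces. So we may take a
complex eigenfunction $\zeta$ with $\xi\zeta=2i\kappa\zeta$. It is an
eigenfunction of the two weighted Laplacians
$\bar\partial^*\bar\partial$ and $\partial^*\partial$, with eigenvalues
$\lambda\pm\kappa$. The soliton equation gives the Bochner identity
\[
 \|\bar\partial^*\bar\partial\zeta\|^2
 =\|\bar\nabla\bar\nabla\zeta\|^2+\|\bar\partial\zeta\|^2
 \quad\text{in }L^2(e^{-f}),
\]
and its conjugate. Thus $\lambda\pm\kappa\in\{0\}\cup[1,\infty)$.

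Suppose that $\lambda\le1$. Then either $\zeta$ is holomorphic or
antiholomorphic, or else $\lambda=1$, $\kappa=0$ and
$\nabla\nabla\zeta=\bar\nabla\bar\nabla\zeta=0$. In the first case $\zeta$
is a multiple of $z^j$ or $\bar z^j$ with $\mu^j\ge1/2$, so $j<N$. In the
second case its real and imaginary parts are potentials of holomorphic
Killing fields. By \eqref{eq:poly}, they are $O(W)$. This proves the first
assertion and shows that $\Pi$ is bounded for $\|\cdot\|_W$.

Choose $l_0$ with $C_1(2\mu^N)^{l_0}<1/2$. Use \eqref{eq:Pbound} outside a
compact set and interior parabolic estimates inside it. This gives
\[
 \|P^{l_0}\zeta\|_W\le\tfrac12\|\zeta\|_W+C\|\zeta\|_{L^2(e^{-f})}.
\]
On the range of $\Pi$, the $L^2$ norm of $P^l\zeta$ decays geometrically.
Iterating the last inequality proves the second assertion.
\end{proof}

\subsection{Contraction between scales}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
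The first assertion is contained in Lemma~\ref{lem:gauge}. Apply that
lemma to two flows $\omega^1,\omega^2$ with the same classes, and put
\[
 \delta_k=\inf_{\sigma\in\mathcal U}
 \bigl\|\sigma^*\omega^2_k(-1)-\omega^1_k(-1)\bigr\|.
\]
Lemmas~\ref{lem:growth} and~\ref{lem:ddbar} give $\delta_k\to0$. If some
$\delta_k$ vanishes, the flows agree at one time up to an element of $G$.
They then agree at all times, by forward and backward uniqueness
\cite{ChenZhu,Kot}. So assume that $\delta_k>0$ for all large $k$.

Choose $l$ with
\begin{equation}\label{eq:choicel}
 4C_1\|P^{l-1}\Pi\|<\tfrac18,\qquad 4C_1(2\mu^N)^l<\tfrac18.
\end{equation}
We claim that $\delta_{k-l}\le\frac12\delta_k$ for all large $k$. This
gives the contradiction $\delta_k\le2^{-m}\delta_{k+ml}\to0$ as
$m\to\infty$. Suppose that the claim fails along a subsequence.

\step{The linearized limit}
Choose $\tau_k\in\mathcal U$ and $\phi_k$ with
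\[
 \tau_k^*\omega^2_k(-1)=\omega^1_k(-1)+\ddb\phi_k,\qquad
 \|\phi_k\|_W\le2\delta_k.
\]
We may assume that $\tau_k$ converges. Its limit preserves $\omega_Z$, so
it lies in $K$. Extend $\phi_k$ forward in time by letting
$\partial_t\phi_k$ be the logarithm of the ratio of the two volume forms.
Then $\tau_k^*\omega^2_k=\omega^1_k+\ddb\phi_k$ at all later times.
Concavity of $\log\det$ gives
\[
 \Delta_{\tau_k^*\omega^2_k}\phi_k\le\partial_t\phi_k
 \le\Delta_{\omega^1_k}\phi_k.
\]
The function $\phi_k$ has polynomial growth. Applying the maximum
principle and \eqref{eq:weight} to each flow, we obtain
$|\phi_k|\le2C_1\delta_kW$.

The functions $w_k=\phi_k/\delta_k$ solve linear parabolic equations whose
coefficients converge smoothly to those of the heat equation along
$\omega_Z(t)$. A subsequence converges on $Z\times(-1,0)$ to a solution
$w$ of that equation, with $|w|\le2C_1W$. Put $\zeta=2\ell^*w(-1/2)$, so
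that $\|\zeta\|_W\le4C_1$.

\step{Passing to the scale $k-l$}
For $j=1,2$, let $L_k^j=\ell^j_{k-1}\cdots\ell^j_{k-l}$, which converges
to $\ell^l$. Set
\[
 \tau_k'=(L_k^2)^{-1}\tau_kL_k^1,\qquad
 \omega_k'=(\tau'_k)^*\omega^2_{k-l}(-1),\qquad
 \zeta_k=2^l(L_k^1)^*w_k(-2^{-l}).
\]
Then $\tau_k'$ converges to an element of $K$, and
\[
 \omega_k'=\omega^1_{k-l}(-1)+\delta_k\,\ddb\zeta_k,\qquad
 \zeta_k\to P^{l-1}\zeta\ \text{ locally uniformly}.
\]
Both $\zeta_k$ and its limit are bounded by
$2C_12^l\bigl(1+(\mu^{lN}+o(1))|z|^N\bigr)$. By \eqref{eq:choicel}, we
have $\|\zeta_k-P^{l-1}\zeta\|_W\le1/8$ for large $k$. By
Lemma~\ref{lem:linear}, $P^{l-1}\zeta=h+\theta+P^{l-1}\Pi\zeta$. Hence
\[
 \|\zeta_k-h-\theta\|_W\le\tfrac14.
\]

\step{Removing the neutral part}
The field $V=\frac12\nabla\theta$ satisfies
$\mathcal L_V\omega_Z=\ddb\theta$ and
$|V|_*+|\nabla_*V|_*\le C(1+|z|)$. Thus
\[
 \exp(-\delta_kV)^*\omega_k'-\omega_k'=-\delta_k(\ddb\theta+\eta_k),
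\]
where $\eta_k\to0$ locally. By \eqref{eq:poly},
$|\eta_k|_*\le C(1+|z|)^{a+1}$. So $\|\eta_k\|\to0$ by
Lemma~\ref{lem:ddbar}. Since $\tau_k'\exp(-\delta_kV)\in\mathcal U$ for
large $k$ and $\ddb h=0$, we conclude that
$\delta_{k-l}\le(\frac14+o(1))\delta_k$. This proves the claim.
\end{proof}

\section{Tangent flows on noncompact surfaces}\label{sec:tangent}

\begin{proposition}\label{prop:smooth}
Let $g(t)$, $0\le t<T<\infty$, be a normalized flow on a noncompact
surface $M$. Every tangent flow at a point $\nu$ at time $T$ is a smooth
noncompact shrinker.
\end{proposition}

\subsection{Quotient annuli}

Put $\varrho=\log(1+|z_1|^2)+\log(1+|z_2|^2)$ on $\C^2$. Call a surface
\emph{standard} if it is biholomorphic to $\{|z|<R\}$ in $B$ or in
$\PP^1\times\C$, or to $\{\varrho<R\}$ in $\C^2$ or in $\Bl_0\C^2$. Here
$0<R\le\infty$. For a nontrivial group $\Gamma\subset U(2)$ acting freely
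on $S^3$, let $A_\Gamma$ be the flat annulus
$\{1/2\le|x|\le2\}/\Gamma$.

\begin{lemma}\label{lem:annulus}
Let $U$ be standard. There are no K\"ahler metrics $g_i$ on $U$ and
embeddings $\psi_i:A_\Gamma\to U$ such that $\psi_i^*g_i$ converges
smoothly to the flat metric.
\end{lemma}

\begin{proof}
Let $X$ be $\PP^1\times\PP^1$ or its blow-up at one point over $z=0$.
Xu--Zhou prove that there is no such sequence when the $g_i$ are K\"ahler
metrics on $X$ and the images lie in $\{|z|<1\}$. This is the proof of
\cite[Lemma~4.4]{XZh} from \cite[Proposition~3.4]{XZh}; the flow enters
there only to place the annuli over a disc. We may rescale $z$. So it
suffices to extend a K\"ahler form $\omega$ from a given compact subset of
$U$ to $X$.

If $U$ is fibred, choose a K\"ahler form $\omega_X$ on $X$ for which the
fibre components have the same areas as for $\omega$. Then
$\omega=\omega_X+\ddb\phi$ on $U$. For a cutoff $\chi(z)$, the form
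$\omega_X+\ddb(\chi\phi)$ is positive along the fibres. It becomes
K\"ahler after we add a large semipositive form from the base, supported
near the support of $d\chi$.

In the other cases, write $\omega=\ddb\phi$ on a shell
$\{R_1\le\varrho\le R_3\}$. Replace $\phi$ there by the regularized maximum
of $\phi$ and $A(\varrho-R_2)$, where $R_1<R_2<R_3$ and $A$ is large. The
resulting form extends by $A\,\ddb\varrho$.
\end{proof}

If a limit in \ref{B3} has an orbifold point, small annuli around that
point and a diagonal argument produce such embeddings. So it suffices to
confine the $\psi_i$ to a standard open set.

\subsection{Pseudoconvex domains}

Fix a tangent flow $Z$ at $\nu$, with scales $\tau_j\to0$, times
$t_j=T-\tau_j$ and embeddings $\psi_j$. The first lemma shows that no end
of $M$ is hidden behind an orbifold point.

\begin{lemma}\label{lem:filling}
Let $p\in Z$ be an orbifold point and let $\delta>0$ be small. For large
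$j$, the hypersurface $\psi_j(\partial B(p,2\delta))$ separates $M$, and
its inner side is compact.
\end{lemma}

\begin{proof}
Work in the $j$-th rescaled flow, and suppose first that the hypersurface
separates. Let $\chi$ vanish on the outer side and equal one on the inner
side, outside the image of $B(p,2\delta)\setminus B(p,\delta)$. We may
assume that $|\nabla\chi|\le C/\delta$ at time $-1$. Put
$w(y)=\int\chi\,d\nu_{y,-1/2;-1}$. The Poincar\'e inequality and the heat
kernel bound give, for \emph{every} $y\in M$,
\[
 w-w^2=\operatorname{Var}(\chi)+\int(\chi-\chi^2)\,d\nu_{y,-1/2;-1}
 \le C\delta^{-2}\delta^4.
\]
Since $M$ is connected, either $w<1/10$ everywhere or $w>9/10$ everywhere.

If a side is noncompact, then $w$ tends at infinity to the value of $\chi$
on that side. So the two sides cannot both be noncompact. The same
argument applies to the covering flows, which are also normalized. A
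nonseparating hypersurface would lift to one with two noncompact sides in
an infinite cyclic cover. Hence the hypersurface separates.

Finally, the outer side carries most of $\nu_{-1}$. Thus
$\int w\,d\nu_{-1/2}=\int\chi\,d\nu_{-1}<1/2$. So $w<1/10$, and the inner
side is compact.
\end{proof}

The next lemma is a local form of the estimates in \cite{TZhang}.

\begin{lemma}\label{lem:local}
Let $\Omega\subset M$ be a compact domain with strictly pseudoconvex
boundary. Suppose that the curvature is bounded near $\partial\Omega$ up
to time $T$. Then there are finitely many disjoint $(-1)$-curves in
$\Omega$ such that $g(t)$ converges smoothly, as $t\nearrow T$, near every
other point of $\Omega$.
\end{lemma}

\begin{proof}
By Grauert's theory \cite{Gra}, the compact curves in $\Omega$ form a
curve $A$ with negative definite intersection matrix. There is also a
plurisubharmonic function that is strictly plurisubharmonic off $A$. Put
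$\theta=\omega_0-T\Ric(\omega_0)$, which has nonnegative degree on each
component of $A$. Let $E$ be the union of the components of degree zero.
They have positive Chern number and negative square, so they are
$(-1)$-curves. They are disjoint by negative definiteness.

For small $\epsilon>0$, the class $[\theta]-\epsilon[E]$ has positive
degree on every component of $A$. Hence it has a representative that is
positive near $A$ \cite[Proposition~3.3]{DP}. Cut off its potential and add
a large multiple of the plurisubharmonic function. By the
Poincar\'e--Lelong formula, we obtain a function $\beta$, smooth on
$\Omega\setminus E$ and tending to $-\infty$ along $E$, such that
$\theta+\ddb\beta\ge c\,\omega_0$.

Write $\omega(t)=\omega_0-t\Ric(\omega_0)+\ddb\phi$, where
$\dot\phi=\log(\omega^2/\omega_0^2)$ and $\phi(0)=0$. The lower bound on
$R$ gives $\dot\phi,\phi\le C$. The function
$H=(T-t)\dot\phi+\phi+2t-\beta$ satisfies
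\[
 \Box H=\tr_\omega(\theta+\ddb\beta)\ge c\tr_\omega\omega_0.
\]
By the parabolic Schwarz inequality, $\log\tr_\omega\omega_0-\Lambda H$ is
a subsolution for large $\Lambda$. It is bounded above on the parabolic
boundary and tends to $-\infty$ along $E$. Hence
$\tr_\omega\omega_0\le Ce^{-\Lambda\beta}$. Since
$\omega^2\le C\omega_0^2$, the metrics are uniformly equivalent to
$\omega_0$ on compact subsets of $\Omega\setminus E$. The interior
estimates of \cite{SW} finish the proof.
\end{proof}

\subsection{Localization of the tangent flow}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
If $Z$ were compact, then $M$ would be compact by Lemma~\ref{lem:filling}.
So $Z$ is noncompact. Suppose that it has an orbifold point $p$. Let
$D\subset Z_\reg$ be any compact connected domain that contains an annulus
around $p$ and carries more than half of the soliton measure. We find a
standard open set, independent of $D$, that contains $\psi_j(D)$ for all
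large $j$ in a subsequence. This contradicts Lemma~\ref{lem:annulus}. We
treat the two cases of Proposition~\ref{prop:ends} separately.

\step{Curvature decaying at infinity}
Take $L$ large. Then $f$ is strictly plurisubharmonic and has no critical
points on $\{f\ge L\}$. Fix a large $j_0$. By Lemma~\ref{lem:filling},
$\psi_{j_0}(\{f=2L\})$ bounds a compact strictly pseudoconvex domain
$\Omega$. By pseudolocality, $|\Rm|\le\tau_{j_0}^{-1}$ on a neighbourhood
of $\psi_{j_0}(\{L\le f\le2L\})$ for $t_{j_0}\le t<T$.

Let $\chi$ be a cutoff supported in $\Omega$ that varies only on this
shell, where it is a fixed function of $f/L$. Then
$|\Delta\chi|\le C/(L\tau_{j_0})$ for all these times. Since
$\frac{d}{dt}\int\chi\,d\nu_t=-\int\Delta\chi\,d\nu_t$, we get
$\nu_t(\Omega)\ge3/4$ for $t\ge t_{j_0}$. Hence $\psi_j(D)$ meets $\Omega$
for large $j$.

Let $U\Subset\Omega$ be a union of disjoint standard neighbourhoods of the
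curves in Lemma~\ref{lem:local}. The diameter of $\psi_j(D)$ tends to
zero, and the flow is smooth up to time $T$ near $\Omega\setminus U$. If
$\psi_j(D)$ met $\Omega\setminus U$ for infinitely many $j$, then $D$ would
carry a parallel frame. This is impossible on an annulus around $p$. So
$\psi_j(D)$ lies in one component of $U$.

\step{A rational curve of square zero}
In this case $M$ contains such curves $F_j$, of area $O(\tau_j)$ at time
$t_j$. Lemma~\ref{lem:fibration} gives a fibration $\pi:M\to\Sigma$, and
$\Sigma$ is noncompact. Every $F_j$ is therefore a fibre, and the area of
the fibres tends to zero at time $T$. So every vertical curve has positive
Chern number. As in \cite[Lemma~2.2]{XZh}, each singular fibre consists of
two $(-1)$-curves. Every fibre thus has a standard neighbourhood. It
remains to show that $\pi(\psi_j(D))$ subconverges to a point of $\Sigma$.

We construct a function $w\ge0$ with $\Box w\le C$ that grows at most
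exponentially on compact time intervals. It will have the property that
$w\le C'$ confines $\pi$ to a compact set and bounds $|d\pi|$.

Suppose that $\Sigma$ is hyperbolic. By Yau's Schwarz lemma, $|d\pi|^2$ is
bounded on compact time intervals. It is a subsolution of the heat
equation, so it is uniformly bounded. Let $w$ be the pullback of a proper
nonnegative function on $\Sigma$ with bounded gradient and Laplacian.

Otherwise $\Sigma$ is $\C$ or $\C^*$, and $\pi$ is a holomorphic function.
Put
\[
 w=\log\bigl(1+|\pi|^2+|d\pi|^2\bigr),
\]
adding $|\pi|^{-2}$ inside the logarithm if $\Sigma=\C^*$. The logarithm
of each summand is a subsolution, hence so is $w$. Outside a compact set,
$\bigl|\log|\pi|\bigr|$ is positive and harmonic. The Cheng--Yau gradient
estimate then shows that $w$ grows at most exponentially.

For $x\in\psi_j(D)$, the monotonicity in \ref{B2} gives
\[
 d_{W_1}(\nu_{x,t_j;0},\nu_0)\le d_{W_1}(\delta_x,\nu_{t_j})
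 \longrightarrow0.
\]
The maximum principle and Gaussian concentration now yield
\[
 w(x,t_j)\le\int w\,d\nu_{x,t_j;0}+CT\le C'.
\]
Thus $\pi(\psi_j(D))$ stays in a compact set and has diameter
$O(\sqrt{\tau_j})$. A subsequence converges to a point, as required.
\end{proof}

\section{Blow-up analysis and the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}\textup{(a)}]
Call a sequence of normalized flows on intervals $[0,t_i']$ \emph{bad} if
the $t_i'$ are bounded and $\sup(t_i'-t)|\Rm|\to\infty$. We must show that
no sequence is bad.

\step{A bad sequence converges to an extinct flow}
For a large integer $A$, let $s_i(A)$ be the first time at which
$(t_i'-t)\sup|\Rm|=A$. After passing to a subsequence, $s_i(A)\to s(A)$ for
every $A$. The numbers $s(A)$ increase to some $T>0$, and the curvature is
uniformly bounded on each $[0,T-\delta]$. Letting $A\to\infty$ slowly, we
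find points $(x_i,s_i)$ with
\[
 s_i\to T,\qquad (t_i'-s_i)|\Rm|(x_i,s_i)\to\infty.
\]
Rescale so that $\min\{s_i,t_i'-s_i\}$ becomes one, and apply
Lemma~\ref{lem:small} and \ref{B4}. In the original flows, this gives
points $(y_i,u_i)$ with $u_i\to T$ and
\[
 \limsup_{i\to\infty}\NN_{y_i,u_i}(\tau)\le-\log2\qquad(0<\tau<T).
\]

Base the flows at points near which $\nu_{y_i,u_i;0}$ is concentrated. A
subsequence converges smoothly to a flow $(M,\omega(t))$ on $(0,T)$, whose
time slices have bounded geometry. The heat kernels converge to a point
$\nu$ at time $T$ with $\NN_\nu\le-\log2$. Let $Z$ be a tangent flow at
$\nu$. Its density is at most $1/2$. By Proposition~\ref{prop:smooth} and
\eqref{eq:densities}, the surface $M$ is compact.

The limit flow is then of Type~I by \cite[Theorem~A]{CHM} and
\cite[Theorem~1.1]{XZh}. So $Z$ is smooth, and it is compact by
\eqref{eq:densities}. Hence $M$ is del Pezzo, and the limiting class
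$\alpha$ at time $T$ satisfies $\alpha^2=\alpha\cdot c_1=0$. The Hodge
index theorem gives $\alpha=0$. We have shown that every bad sequence
subconverges to a flow on a del Pezzo surface with
\begin{equation}\label{eq:extinct}
 [\omega(t)]=2\pi(T-t)c_1(M).
\end{equation}

\step{Excluding the extinct limit}
For large $i$, the surface $M_i$ is del Pezzo by Lemma~\ref{lem:delpezzo}.
Write
\[
 [\omega_i(t)]=\alpha_i+2\pi(T_i-t)c_1,\qquad \alpha_i\cdot c_1=0.
\]
Then $T_i\to T$. Also $t_i'<T_i$, since $[\omega_i(t)]\cdot c_1>0$. Choose
$A$ larger than $\sup(T-t)|\Rm|$ for the limit flow, and larger than
$\max|\Rm|$ for the soliton of $M$. Increasing $A$ if necessary, let $s_i$
be the first time at which $(T_i-t)\max|\Rm|=A$. Then $s_i\to T$, so
$\lambda_i=T_i-s_i\to0$. Consider the flows
\[
 \widetilde\omega_i(t)=\lambda_i^{-1}\omega_i(T_i+\lambda_it).
\]
They satisfy $|\Rm|\le A/|t|$ for $t\le-1$, with equality somewhere at
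$t=-1$.

Restart these flows at $t=-1$. After a fixed rescaling they are normalized
by \ref{B1}, and they form a bad sequence. So \eqref{eq:extinct} applies to
them, and $\alpha_i^2/\lambda_i^2\to0$ along a subsequence. The
intersection form is negative definite on $c_1^\perp$, so
$\alpha_i/\lambda_i\to0$.

The flows $\widetilde\omega_i$ have bounded volume at time $-1$. On
$(-\infty,-1]$ they therefore subconverge to a compact model flow with
class $-2\pi tc_1$. By Proposition~\ref{prop:unique}, this is the soliton
flow of a del Pezzo surface $M'$. Its soliton has $\max|\Rm|=A$. But by
Lemma~\ref{lem:delpezzo}, the solitons of the $M_i$ converge both to the
soliton of $M$ and to that of $M'$. This contradicts the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ancient}]
Proposition~\ref{prop:unique} proves (a) and the uniqueness in (b) for
compact flows and for flows with BCCD blow-down. If the blow-down is
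Gaussian, then $\Theta_\infty=1$ and the flow is Euclidean.

\step{Cylindrical and FIK blow-downs}
Let $Z$ be one of these two shrinkers. Then $M$ contains a persistent
curve $F$, so the maximal time $T$ of the flow is finite. Any two
persistent curves in $M$ lie in the image of one convergence embedding.
Since $H_2(Z;\Z)=\Z$, adjunction shows that they are homologous.

We have $\sup|\Rm|\ge c/(T-t)$. By Theorem~\ref{thm:canonical}(a), suitable
pointed rescalings by $(T-t_i)^{-1}$ converge to a nonflat model flow as
$t_i\nearrow T$. That flow contains a persistent curve, because its
blow-down does. Hence $M$ contains persistent curves of area $O(T-t_i)$ at
time $t_i$. It follows that the area of $F$ tends to zero at time $T$.

Take $x\in F$, and let $\nu$ be a limit of the kernels $\nu_{x,t}$ as
$t\nearrow T$. Because the singularity is of Type~I, a tangent flow at
$\nu$ is a smooth limit based at $x$ \cite{EMT}. It is noncompact and
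contains a limit of $F$, so it is not flat. All its persistent curves have
square $F^2$, so it is isomorphic to $Z$. The monotone function $\NN_\nu$
thus has the same limit at $0$ and at $\infty$. It is constant, and the
flow is the soliton flow of $Z$.

This proves (a) and uniqueness. It also proves existence whenever
$\alpha\in\R c_1(M)$, and in particular on the first three surfaces of
\eqref{eq:four}.

\step{Existence on del Pezzo surfaces}
After a time translation, assume that $\alpha\ne0$ and $\alpha\cdot c_1=0$.
Let $\eta$ be a closed $(1,1)$-form in the class $\alpha$, and let
$\omega_M$ be the soliton. Let $\omega^\epsilon(t)$ be the flow starting
from $\omega_M+\epsilon\eta$ at time $-1$. The flows
$\epsilon^{-1}\omega^\epsilon(\epsilon t)$ have the classes
\eqref{eq:class}. By \cite{TZhang}, they exist on $[-1/\epsilon,T_\alpha)$,
where $T_\alpha$ is the time at which this class ceases to be K\"ahler.

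Theorem~\ref{thm:canonical}(a) gives $|\Rm|\le C/(T_\alpha-t)$, uniformly
as $\epsilon\to0$. So a subsequence converges to a compact model flow. By
Lemma~\ref{lem:delpezzo}, the limit lives on $M$ and the convergence is
realized by automorphisms. These act on $H^2(M;\R)$ through a finite
group. After one further pullback, the limit has the classes
\eqref{eq:class}.

\step{Existence on $B$}
Let $X=\Bl_p(\PP^1\times\PP^1)$, and let $E_1\cup E_2$ be the singular
fibre of one projection. Choose K\"ahler forms $\omega^\epsilon(0)$,
converging smoothly to a K\"ahler form as $\epsilon\to0$, for which $E_1$
has area $2\pi$ and $E_2$ has area $2\pi+\epsilon$. Take the area of the
base large, so that the flows exist on $[0,1)$ \cite{TZhang}.

By Theorem~\ref{thm:canonical}(a), the flows
$\epsilon^{-1}\omega^\epsilon(1+\epsilon t)$, based at $E_1\cap E_2$,
subconverge to a model flow. It is noncompact, because the volumes tend to
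infinity. At time $-1$ the curves $E_1,E_2$ have bounded area, hence
bounded diameter. They converge to compact cycles of Chern number one, with
areas $2\pi$ and $2\pi+1$. So the K\"ahler class of the limit is not a
multiple of $c_1$, and by (a) the limit lives on $B$.

The space $H^2(B;\R)/\R c_1$ is a line. Rescaling, exchanging $E_1$ and
$E_2$, and translating time therefore produce every
$\alpha\notin\R c_1$ from this one flow. This completes (b) and shows that
there are exactly five noncompact flows.

It remains to describe the singularity of the fifth flow. The persistent
curves of $B$ are $E_1$, $E_2$ and the smooth fibres. As above, the area of
one of them tends to zero at the maximal time. This happens only for the
smaller of $E_1$ and $E_2$. A tangent flow at a point of that curve is
nonflat and has no rational curve of square zero. So it is the FIK soliton.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}\textup{(b)} and \textup{(c)}]
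Let $r_i$ be the supremum of the radii $r$ for which $|\Rm|\le r^{-2}$ on
$B_{t_i}(x_i,r)\times[t_i-r^2,t_i]$. Then $r_i\to0$. By (a), the flows
$r_i^{-2}g_i(t_i+r_i^2t)$ satisfy $|\Rm|\le C/|t|$. By \ref{B1}, they
subconverge for $t<0$ to a model flow with base point $x_\infty$.

Wherever the curvature of the limit is locally bounded as $t\nearrow0$,
pseudolocality and Shi's estimates extend the convergence to $t=0$. The
choice of $r_i$ shows that this holds near $x_\infty$. If the limit were
flat, the convergence would extend to $t=0$ everywhere, contradicting the
maximality of $r_i$. So the limit is not flat. Being of Type~I, it is not
Ricci-flat either. The strong maximum principle gives $R(x_\infty,0)>0$.
Hence $r_i^2Q_i$ has a positive limit, and (b) follows.

For (c), let $C_0$ be the supremum of $(T'-t)|\Rm|$ over the nonflat flows
of Theorem~\ref{thm:ancient}(c), where $T'$ is the maximal time. It is
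finite by (a). Given $t_i\nearrow T$, rescale by $(T-t_i)^{-1}$ about
points where the curvature at time $t_i$ is almost maximal. The limit is a
model flow defined for $t<0$. It is noncompact unless $M$ is del Pezzo, and
then its curvature at time $-1$ is at most $C_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:automatic}]
Suppose that $|t_i|\,|\Rm|(x_i,t_i)\to\infty$ with $t_i\to-\infty$. Rescale
by $2/|t_i|$ about these points. Lemma~\ref{lem:small} produces a shrinker
with an orbifold point. By \ref{B4} and \ref{B1}, we get
$\Theta_\infty\le1/2$. By Lemma~\ref{lem:annulus}, the surface is not
standard, so it is none of the surfaces \eqref{eq:four}.
\end{proof}

\end{document}
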